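\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\HP}{\mathbb HP}
\newcommand{\CPm}{\mathbb CP^\infty_{-1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathbf r}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\trc}{trc}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\sh}[1]{\medskip\noindent\textbf{#1}\par\nobreak\smallskip\noindent}

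\title{The smooth Whitehead spectrum of a point at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19D10; Secondary 11R23, 19D55, 19F27, 55P42}
\keywords{Algebraic $K$-theory, topological cyclic homology, Thom class,
Iwasawa module, Kummer--Vandiver conjecture, concordance}

\begin{document}

\begin{abstract}
Let $p$ be any prime. The $p$-completed smooth Whitehead spectrum $Wh(*)$
is known to be the fiber of a map out of $\Sigma\CPm$. We identify this
map, and so determine the homotopy type. At regular primes, including~$2$,
the map is given by the $K$-theory Thom class. At irregular primes it is an
explicit matrix made from presentations of cyclotomic Iwasawa modules, and a
closed formula in terms of $p$-adic $L$-functions holds if and only if $p$
satisfies the Kummer--Vandiver conjecture. At all odd primes we compute the
cokernel of $\pi_*A(*)\to K_*(\Z)$, and the cohomology of $Wh(*)$ as a module
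over the Steenrod algebra, with no extension left open.
\end{abstract}

\maketitle

\section{Introduction}

The smooth Whitehead spectrum $Wh(*)$ is the complement of the sphere
spectrum $S$ in Waldhausen's $A(*)$, and governs the concordances of high
dimensional discs. After completion at a prime $p$ it lies in a cofiber
sequence
\begin{equation}\label{eq:basic}
\hofib(\trc_\Z)\longrightarrow Wh(*)\longrightarrow\Sigma\CPm
\xrightarrow{\ d\ }\Sigma\hofib(\trc_\Z),
\end{equation}
where $\trc_\Z\colon K(\Z)\to TC(\Z)$ is the cyclotomic trace. Rognes
identified the first term at $p=2$ \cite{Ro1} and at odd regular primes
\cite{Ro2}. In the latter case he also described the homotopy groups of
$Wh(*)$, and its cohomology up to an extension. Blumberg and Mandell
\cite{BM1,BM2,BM3} extended the results on the first term and on the homotopy
groups to all odd primes. These papers leave the map $d$ undetermined, and
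with it the homotopy type of $Wh(*)$. Here we determine both, at every prime.

The paper runs as follows.

Section~2 fixes notation and states the results that we quote. In Section~3
we write $KU^0(\CPm)=x^{-1}\Z_p[[x]]$, with Thom class $U=x^{-1}$, and prove
in~\ref{thm:psi} that every $K$-theory class pulled back from $TC(\Z)$ is
fixed by Coleman's trace operator. There are few such classes, and the rest
of the paper rests on this fact.

In Section~4 the prime is odd. The spectrum $\CPm$ is a wedge of $S$ and of
summands $\CP[a]$, for $-1\le a\le p-3$. Let $\ell_a$ be the connective Adams
summand with the same bottom cell as $\CP[a]$, and let $c$ be the
cokernel-of-$J$ spectrum. Our main theorem, \ref{thm:main}, is an equivalence
$Wh(*)\simeq\Sigma c\vee\bigvee_a\Sigma V_a$, where
$V_{-1}=\hofib(U\colon\CP[-1]\to\ell_{-1})$, $V_0=\CP[0]$, and
\begin{equation}\label{eq:intro}
V_a=\hofib\left(\begin{pmatrix}h_a&\nu\\0&\rho\end{pmatrix}\colon
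\CP[a]\vee\ell_a^{\,s}\longrightarrow\ell_a\vee\ell_a^{\,t}\right)
\qquad(1\le a\le p-3).
\end{equation}
Here $h_a$ is an explicit power series, $\rho$ presents an eigenspace of the
$p$-ramified Iwasawa module of $\Q(\mu_{p^\infty})$, and $\nu$ records the
decomposition group at~$p$. No hypothesis is made on~$p$. Under the
Kummer--Vandiver conjecture this reduces to a closed formula, \ref{thm:closed}.
For regular $p$ the formula reads
\begin{equation}\label{eq:regular}
Wh(*)\simeq\Sigma c\vee\Sigma\HP^\infty\vee
\Sigma\hofib\bigl(U\colon\CP[\odd]\to\Sigma^{-2}ko\bigr),
\end{equation}
where $\CP[\odd]$ is the wedge of the $\CP[a]$ with $a$ odd.

Section~5 treats $p=2$. We show in~\ref{thm:two} that $Wh(*)$ is the cofiber
of the unique lift of the Thom class to the fiber of Rognes's map
$\delta\colon\Sigma^{-2}ku\to\Sigma^4ko$. The same description holds at all
regular primes.

In Section~6 we turn to homotopy groups. Away from $2$, the cokernel of
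$\pi_{4i+1}A(*)\to K_{4i+1}(\Z)$ is cyclic, and its order is the odd part of
the denominator of $B_{2i}/4i$; see~\ref{thm:index}. This answers the question
left open in \cite[3.9]{Ro2} and in the introduction to \cite{BM1}. We also
show in~\ref{thm:converse} that the closed formula implies the
Kummer--Vandiver conjecture at $p$. Thus the arithmetic input in
\eqref{eq:intro} cannot be replaced by that formula without proving the
conjecture.

In Section~7 we compute $H^*(Wh(*);\F_p)$ over the Steenrod algebra for all
odd~$p$; see~\ref{thm:coh}. At regular primes this resolves the extension in
\cite[5.4]{Ro2}. Section~8 gives a consequence for concordances. We work one
prime at a time. We do not study the rational gluing of the completions, nor
the $2$-primary part of the cokernel in~\ref{thm:index}.

The linearization map $TC(S)\to TC(\Z)$ was studied by Klein and Rognes
\cite{KR}, who showed that it is onto the free part of the homotopy in
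positive degrees $\not\equiv1\bmod 2p-2$, and that this fails in the remaining
residue class. Madsen and Schlichtkrull \cite{MS} compared the circle transfer
fibration with the fibration of the unitary group defined by an Adams
operation. The work closest to Section~3 is that of Devalapurkar and Raksit
\cite{DR}. For odd $p$ they give a homotopy theoretic description of $TC(\Z)$,
show that linearization respects its splitting, and compute the fiber of the
$K(1)$-localized map by a square involving $TC^-$ and $TP$. At odd primes
\ref{thm:psi} may well be derivable from that square. Our proof is independent
of it and includes $p=2$. The comparison of $TC^-$ and $TP$ after
$K(1)$-localization is familiar from \cite{BCM}, and the fixed points of the
trace operator come from the work of Coleman \cite{Col} and Fontaine; see
\cite{CC}.

\section{Topological and algebraic $K$-theory}

All spectra and smash products are completed at $p$, unless we say otherwise.
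Maps between the bounded below spectra of finite type that occur here form
compact groups, and there are no $\lim^1$-terms.

\sh{Operations and power series}
We have $KU^1(KU)=0$ and $KU^0(KU)=\Lambda=\Z_p[[\Z_p^\times]]$, where
$\gamma\in\Z_p^\times$ acts as the Adams operation $\psi^\gamma$ \cite{Mi}.
For $\theta\in\Lambda$ let $\theta(k)\in\Z_p$ be its effect on $\pi_{2k}KU$.
The values $\theta(k)$ for $k>0$ determine $\theta$.

Put $R=KU^0(\CP^\infty_+)=\Z_p[[x]]$, where $1+x$ is the Hopf line bundle.
Let $\CPm$ be the Thom spectrum of minus that bundle. The Thom isomorphism
identifies $KU^0(\CPm)$ with $x^{-1}R$, with Thom class $U=x^{-1}$, and
$\psi^\gamma$ acts by the substitution $1+x\mapsto(1+x)^\gamma$. Write the
Chern character of $g\in x^{-1}R$ as
\[
g(e^y-1)=m_{-1}(g)\,y^{-1}+\sum_{k\ge0}m_k(g)\,\frac{y^k}{k!}.
\]
Then $m_k(\theta g)=\theta(k)m_k(g)$, and $m_k(U)=B_{k+1}/(k+1)$ for $k\ge0$.
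The value of $g$ on the bottom cell is $m_{-1}(g)$. The stable Hurewicz image
in $H_{2k}(\CP^\infty)$ has index $k!$ \cite[2.1]{Mo}. Hence, for $g\in R$ and
$k\ge1$,
\begin{equation}\label{eq:hur}
\operatorname{im}\bigl(g_*\colon\pi_{2k}\Sigma^\infty\CP^\infty\to
\pi_{2k}KU=\Z_p\bigr)=m_k(g)\Z_p .
\end{equation}

\sh{Eigenspectra}
Let $p$ be odd and $q=2p-2$. We index residues modulo $p-1$ by
$-1\le a\le p-3$. Let $e_a\in\Lambda$ be the idempotent with $e_a(k)=1$
precisely when $k\equiv a$. The ring $\Lambda_a=e_a\Lambda$ is local, with
maximal ideal $\mm$, and $\theta\in\Lambda_a$ is a unit if and only if
$\theta(k)$ is a unit for some $k\equiv a$. There is a splitting
\cite[\S3]{Ro2}
\[
\CPm\simeq S\vee\bigvee_a\CP[a],
\]
where $\CP[a]$ has one $2k$-cell for each $k\equiv a$ with $k\ge-1$, $k\ne0$.
For $a\ne-1$ it is also a summand of $\Sigma^\infty\CP^\infty$, and the even
summands make up $\HP^\infty$. We have $KU^0(\CP[a])=e_axR$ for $a\neq-1$, and
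$KU^0(\CP[-1])=e_{-1}x^{-1}R$.

Let $\ell$ be the connective Adams summand. Let $\ell_a$ be the connective
cover of $e_aKU$ that starts in the degree of the bottom cell of $\CP[a]$.
Thus $\ell_a\simeq\Sigma^{2a}\ell$ for $a\ne0$, and $\ell_0\simeq\Sigma^q\ell$.
By connectivity,
\[
[\CP[a],\ell_a]=KU^0(\CP[a]),\qquad[\ell_a,\ell_a]=\Lambda_a .
\]
The wedge of the $\ell_a$ with $a$ odd is $\Sigma^{-2}ko$. As usual
$j=\hofib(\psi^\gamma-1\colon\ell\to\ell_0)$ for a topological generator
$\gamma$ of $\Z_p^\times$, and $c$ is the fiber of the unit $e\colon S\to j$.

\sh{Topological cyclic homology of the sphere}
Let $p$ be any prime. For a bounded below cyclotomic spectrum $X$, Nikolaus
and Scholze \cite{NS} give a cofiber sequence
\[
TC(X)\longrightarrow X^{hS^1}\xrightarrow{\varphi_X-\can}X^{tS^1}
\xrightarrow{\ \partial\ }\Sigma TC(X).
\]
The fiber of $\can$ is $\Sigma X_{hS^1}$. If $X$ is a commutative cyclotomic
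ring spectrum then $\varphi_X$ and $\can$ are ring maps.

We need the calculation of $TC(S)$ from \cite{BHM}, in the form of
\cite[IV.3]{NS}, with coefficients. Let $E^\triv$ be a bounded below spectrum
$E$ with the trivial cyclotomic structure, so that $THH(S)=S^\triv$. Then
$E^{hS^1}=E\vee\bar E$ with $\bar E=F(\CP^\infty,E)$, and the Frobenius is
$\can\circ[p]^*$, where $[p]$ is the self-map of $\CP^\infty$ of degree $p$.
The map $[p]^*-1$ is zero on $E$. It is an equivalence on $\bar E$, because
$[p]$ is zero on reduced mod $p$ homology. The norm sequence for
$S^{-\mathbb C}\wedge E$ is
\begin{equation}\label{eq:norm}
\Sigma\CPm\wedge E\longrightarrow\bar E\xrightarrow{\can}E^{tS^1}
\xrightarrow{\ \partial_0\ }\Sigma^2\CPm\wedge E .
\end{equation}
We obtain a splitting, natural in $E$,
\begin{equation}\label{eq:TCE}
TC(E^\triv)\simeq E\vee(\Sigma\CPm\wedge E),\qquad\partial=(0,\partial_0).
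\end{equation}
By naturality it is the smash product of $E$ with the splitting for $S$.

\sh{The linearization map}
Let $L$ denote the linearization maps $A(*)\to K(\Z)$ and $TC(S)\to TC(\Z)$.
Let
\[
\lambda\colon\Sigma\CPm\longrightarrow TC(\Z)
\]
be the restriction of $L$ to the second summand of \eqref{eq:TCE}.

\begin{theorem}[Dundas \cite{Du}, Waldhausen {\cite[1.2]{Wa}}]\label{thm:dundas}
The two maps $L$ and the cyclotomic traces form a homotopy Cartesian square.
The common fiber of the maps $L$ is $(2p-3)$-connected, and its homotopy group
in degree $2p-2$ is $\Z/p$.
\end{theorem}

Dividing by the unit $S$ gives \eqref{eq:basic}, where $d$ is $\lambda$
followed by the map from $TC(\Z)$ to the cofiber of $\trc_\Z$.

\sh{The trace map of the integers}
Let $p$ be odd. Let $M$ be the Galois group of the maximal abelian pro-$p$
extension of $\Q(\mu_{p^\infty})$ unramified outside $p$. Let $M'$ be the
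Galois group of the maximal abelian pro-$p$ extension of
$\Q_p(\mu_{p^\infty})$. Both are $\Lambda$-modules, through the cyclotomic
character. For $1\le a\le p-3$ put
\[
N_a=e_a(M(-1)),
\]
where $(-1)$ is the Tate twist. This is a finitely generated
$\Lambda_a$-module of projective dimension at most one, while $e_a(M'(-1))$ is
free of rank one \cite[\S8, \S13]{DM}. Let $z_a\in N_a$ be the image of a
generator of the latter. Let $\Cl_\infty$ be the inverse limit of the $p$-parts
of the class groups of the fields $\Q(\mu_{p^n})$. Their primes above $p$ are
principal, so class field theory gives
\begin{equation}\label{eq:cft}
N_a/\Lambda_az_a\cong e_a(\Cl_\infty(-1)).
\end{equation}

\begin{theorem}[B\"okstedt--Madsen, Dwyer--Mitchell, Rognes, Blumberg--Mandell]
\label{thm:odd}
For $p$ odd there are splittings
\[
K(\Z)\simeq j\vee\bigvee_a\Sigma Y_a,\qquad
TC(\Z)\simeq j\vee\Sigma j\vee\bigvee_a\Sigma\ell_a ,
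\]
in which $j$ carries the unit, with the following properties.

{\rm(a)} The map $\trc_\Z$ is the wedge of the identity of $j$, the map
$*\to\Sigma j$, and the suspensions of maps $\tau_a\colon Y_a\to\ell_a$.

{\rm(b)} $Y_{-1}\simeq*$, and $\tau_0$ is an equivalence.

{\rm(c)} For $1\le a\le p-3$ the spectrum $Y_a$ is the $0$-connected cover of
its $K(1)$-localization, $KU^1(Y_a)=0$ and $KU^0(Y_a)\cong N_a$. On $KU^0$ the
map $\tau_a$ induces the natural homomorphism $e_a(M'(-1))\to N_a$.
\end{theorem}

See \cite{BoM}, \cite[3.3]{Ro2} and \cite[\S2, 3.1, 4.4]{BM1}, or the summary
in \cite[\S2]{BM3}, where the index is $i=a+1$. These results use the
Lichtenbaum--Quillen conjecture, now a theorem of Rost and Voevodsky. The
isomorphisms in (c) are those of \cite[1.7, \S13]{DM}. They come from \'etale
descent over the cyclotomic towers, and are natural for $\Z[1/p]\to\Q_p$.

Now let $p=2$. Regard $\Sigma^{-2}ku$ as the $(-3)$-connected cover of $KU$.
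Let $r\colon KU\to KO$ be realification and $\beta$ the Bott class.

\begin{theorem}[Rognes {\cite[3.13]{Ro1}}]\label{thm:rognes}
At $p=2$ the fiber of $\trc_\Z$ is the fiber of a map
$\delta\colon\Sigma^{-2}ku\to\Sigma^4ko$ that covers
$\Sigma^4r\circ\beta^{-2}\circ(\psi^3-1)\colon KU\to\Sigma^4KO$.
\end{theorem}

See \cite[\S5]{BMY} and \cite{Cho} for the relation of this to arithmetic
duality.

\section{The linearization map in topological $K$-theory}

\sh{The trace operator}
Let $\OO$ be the $p$-adic completion of $R[1/x]$, and let $\varphi$ be the
continuous ring endomorphism of $\OO$ with $\varphi(1+x)=(1+x)^p$. Each element
of $\OO$ is uniquely a sum $\sum_{i=0}^{p-1}(1+x)^i\varphi(f_i)$, and the
operator $\Psi$ sends this sum to $f_0$. Let $\res(f)$ be the coefficient of
$x^{-1}$ in $f/(1+x)$. We use these standard facts \cite[Chapter~I]{Cz}. The
operator $\Psi$ preserves $R$ and commutes with $\Lambda$, and $\Psi\varphi=1$.
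The kernel of $\Psi$ on $R$ is the free $\Lambda$-module on $1+x$. Finally,
\begin{equation}\label{eq:res}
\res(\varphi(f)g)=\res(f\,\Psi g),\qquad
\res(\psi^\gamma f)=\gamma^{-1}\res(f).
\end{equation}
Since $x^{-1}=\sum_{i=0}^{p-1}(1+x)^i\varphi(x^{-1})$, we have $\Psi U=U$. Put
\[
D=\{g\in x^{-1}R\mid\Psi g=g\}.
\]

\sh{The residue pairing}
Write $x=\beta\bar x$ with $\bar x\in ku^2(\CP^\infty)$. The homotopy of
$ku^{tS^1}$ is obtained from that of $ku^{hS^1}$ by inverting $\bar x$, so it
is $\bar x^{-n}R$ in degree $2n$ and zero in odd degrees. Inverting $\beta$
gives $R[1/x]$ in degree zero. Completing then gives
$\pi_0L_{K(1)}ku^{tS^1}=\OO$.

Take $E=ku$ in \eqref{eq:norm} and invert $\beta$, without completing. The map
$\partial_0$ identifies $R[1/x]/xR$ with $KU_{-2}(\CPm)$. For $f\in R[1/x]$ and
$g\in KU^0(\CPm)$, let $\langle f,g\rangle\in\pi_{-2}KU\cong\Z_p$ be the value
of $g$ on $\partial_0f$.

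\begin{lemma}\label{lem:pair}
There is a unit $u\in\Z_p$ with $\langle f,g\rangle=u\res(fg)$ for all $f$
and $g$.
\end{lemma}

\begin{proof}
By the universal coefficient theorem, $\langle\ ,\ \rangle$ identifies
$x^{-1}R$ with the $\Z_p$-linear dual of $R[1/x]/xR$. So does the pairing
$\res(fg)$. Each element of $\pi_*ku^{hS^1}$ defines an equivariant self-map of
$ku$, and the norm sequence is natural for such maps. Hence $\partial_0$ is
$R$-linear for the cap product, and $\langle hf,g\rangle=\langle f,hg\rangle$
for $h\in R$. The two identifications therefore differ by an $R$-linear
automorphism of $x^{-1}R$. That is, $\langle f,g\rangle=\res(ufg)$ for some
$u\in R^\times$.

Naturality for the ring map $\psi^\gamma\colon ku\to ku$ gives
$\langle\psi^\gamma f,\psi^\gamma g\rangle=\gamma^{-1}\langle f,g\rangle$.
Comparing with \eqref{eq:res} we find $\psi^\gamma u=u$ for all $\gamma$. Then
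$m_k(u)=0$ for $k>0$, so $u$ is constant.
\end{proof}

\begin{theorem}\label{thm:psi}
For every prime $p$, the image of
\[
\lambda^*\colon KU^1(TC(\Z))\longrightarrow KU^1(\Sigma\CPm)=x^{-1}R
\]
is contained in $D$.
\end{theorem}

\begin{proof}
Let $X=THH(\Z)\wedge ku^\triv$, a commutative cyclotomic ring spectrum. The map
$TC(\Z)\wedge ku\to TC(X)$ is an equivalence. Indeed, this is clear with a
finite spectrum in place of $ku$, while $ku$ has finite type and $TC$ lowers
connectivity by at most one. Under this equivalence the unit $ku^\triv\to X$
induces $L\wedge1$.

The spectrum $X$ is an $H\Z$-module, so it is $K(1)$-acyclic, and so is its
colimit $X_{hS^1}$. Hence $\can\colon X^{hS^1}\to X^{tS^1}$ is a
$K(1)$-equivalence. We obtain a ring endomorphism
\[
\Phi=\varphi_X\circ\can^{-1}\quad\text{of}\quad B=\pi_0L_{K(1)}X^{tS^1}.
\]
The boundary $\partial\colon B\to\pi_{-1}L_{K(1)}TC(X)$ satisfies
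$\partial\Phi=\partial$.

The unit $ku^\triv\to X$ induces a ring homomorphism $i\colon\OO\to B$. On
$R=\pi_0ku^{hS^1}$ the map $[p]^*$ is $\varphi$, so $\Phi i(f)=i(\varphi f)$ for
$f\in R$. Both sides of this equation are ring homomorphisms on $R[1/x]$.
It therefore holds for all $f\in R[1/x]$.

Let $\kappa\in KU^1(TC(\Z))$ and $g=\lambda^*\kappa$. The composite
$TC(\Z)\wedge ku\to\Sigma KU\wedge ku\to\Sigma KU$ induces
$\kappa_*\colon\pi_{-1}L_{K(1)}TC(X)\to\pi_{-2}KU\cong\Z_p$. By \eqref{eq:TCE}
and~\ref{lem:pair},
\[
\kappa_*\partial i(f)=u\res(fg)
\]
for $f\in R[1/x]$. Both sides are additive, and $\OO=R[1/x]+p^n\OO$ for all $n$,
so the formula holds for all $f\in\OO$. For $f\in R[1/x]$ we conclude that
\[
u\res(f\,\Psi g)=u\res(\varphi(f)g)=\kappa_*\partial\Phi i(f)
=\kappa_*\partial i(f)=u\res(fg).
\]
Thus $\Psi g=g$.
\end{proof}

\sh{The fixed points}
Let $I\subset\Lambda$ be the augmentation ideal. Since
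$\Psi(1-\varphi)=\Psi-1$, an element $h\in R$ lies in $D$ if and only if
$(1-\varphi)h=\theta_h\cdot(1+x)$ for some $\theta_h\in\Lambda$. The operator
$1-\varphi$ is zero on constants. On $xR$ it is invertible, with inverse
$\sum_{n\ge0}\varphi^n$. Hence $h\mapsto\theta_h$ gives an exact sequence of
$\Lambda$-modules
\begin{equation}\label{eq:coleman}
0\to\Z_p\to D\cap R\to I\to0,\qquad\theta_h(k)=(1-p^k)m_k(h).
\end{equation}
Moreover $D=\Z_pU\oplus(D\cap R)$, and $(1-\gamma\psi^\gamma)U\in D\cap R$ for
all $\gamma$.

For $p$ odd we define classes $h_a\in KU^0(\CP[a])$ by
\[
h_{-1}=e_{-1}U,\qquad
h_0=\sum_{n\ge0}\varphi^ne_0(\psi^{1+p}-1)(1+x),\qquad
h_a=\sum_{n\ge0}\varphi^ne_a(1+x)\quad(1\le a\le p-3).
\]
For positive $k\equiv a$ we have
\begin{equation}\label{eq:moments}
m_k(h_0)=\frac{(1+p)^k-1}{1-p^k},\qquad
m_k(h_a)=\frac1{1-p^k}\quad(1\le a\le p-3).
\end{equation}

\begin{lemma}\label{lem:Dodd}
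For $p$ odd, $D\cap KU^0(\CP[a])$ is the free $\Lambda_a$-module on $h_a$, and
$D$ is the direct sum of these modules and the constants.
\end{lemma}

\begin{proof}
By \eqref{eq:coleman}, $D\cap e_axR\cong e_aI$. This is $\Lambda_a$ for
$a\ne0$ and $(\psi^{1+p}-1)\Lambda_0$ for $a=0$, which settles the cases
$a\ne-1$. In the remaining eigenspace
$e_{-1}D=\Z_ph_{-1}\oplus(D\cap e_{-1}xR)$. Put $\gamma=1+p$ and
$h=(1-\gamma\psi^\gamma)h_{-1}$. Then
\[
\theta_h(p-2)=(1-p^{p-2})(1-\gamma^{p-1})\frac{B_{p-1}}{p-1}
\]
is a unit, by von Staudt's theorem. So $h$ freely generates
$D\cap e_{-1}xR$, and $h_{-1}$ freely generates $e_{-1}D$.
\end{proof}

\begin{lemma}\label{lem:Dtwo}
Let $p=2$. If $g\in D$ and $m_k(g)=0$ for all even $k>0$, then
$g\in\Lambda U$.
\end{lemma}

\begin{proof}
The class $U$ satisfies the hypothesis, so after subtracting a multiple of it
we may assume that $g\in R$. Then $(1+\psi^{-1})\theta_g$ vanishes at all
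$k>0$, so it is zero. Hence $\theta_g\in(1-\psi^{-1})\Lambda$.

In particular, for $h=(1-3\psi^3)U$ we can write
$\theta_h=(1-\psi^{-1})\zeta$. Since
\[
2\zeta(1)=\theta_h(1)=(1-2)(1-9)B_2/2=2/3,
\]
the element $\zeta$ is a unit of the local ring $\Lambda$. Thus
$\theta_g\in\Lambda\theta_h$, and by \eqref{eq:coleman} the class $g$ lies in
$\Lambda h+\Z_p$. The constants lie in $\Lambda U$, because
$(1+\psi^{-1})U=-1$.
\end{proof}

\section{Splittings at odd primes}

In this section $p$ is odd.

\sh{The components of the linearization map}
The spectrum $\CP[a]$ has no cells in degrees where $j$, or $\ell_b$ for
$b\ne a$, has homotopy. So all maps from it to these spectra are null. Also
$\pi_0\ell_b=0$ for all $b$. After projecting away from the summand $j$ of
$TC(\Z)$, the map $\lambda$ is therefore the suspension of a wedge of maps
\[
S\longrightarrow j,\qquad\lambda_a\colon\CP[a]\longrightarrow\ell_a .
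\]
This diagonal form is known \cite{BM1,DR}. The first map is a unit multiple of
$e$, since $L$ is an isomorphism on $\pi_1$.

\begin{proposition}\label{prop:lambda}
For each $a$ there is a unit $\theta_a\in\Lambda_a$ with
$\lambda_a=\theta_ah_a$. Hence $\lambda^*$ is an isomorphism from
$KU^1(TC(\Z))$ onto $D$.
\end{proposition}

\begin{proof}
Apply \ref{thm:psi} to the class $TC(\Z)\to\Sigma\ell_a\to\Sigma KU$. By
\ref{lem:Dodd} we get $\lambda_a=\theta_ah_a$ for some
$\theta_a\in\Lambda_a$.

For $a\ne0$ the bottom homotopy group of $\Sigma\ell_a$ lies in degree
$2a+1<2p-3$. By \ref{thm:dundas} the map $\lambda_a$ is onto in the bottom
degree, so $\theta_a(a)$ is a unit.

For $a=0$, \ref{thm:dundas} shows that the cokernel of $\lambda_0$ on $\pi_q$
has order at most $p$. By \eqref{eq:hur} this cokernel is
$\Z_p/\theta_0(p-1)m_{p-1}(h_0)$. By \eqref{eq:moments} the second factor is
divisible by $p$, so $\theta_0(p-1)$ is a unit.

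Finally $KU^1(j)=0$, and $KU^1(\Sigma j)$ maps isomorphically to the constants.
The last assertion now follows from \ref{lem:Dodd}.
\end{proof}

From now on we use the $\theta_a$ to adjust the splitting of $TC(\Z)$, so that
$\lambda_a=h_a$.

\sh{The homotopy type}
For $1\le a\le p-3$ choose generators $n_1,\dots,n_s$ of $N_a$, and a basis
$\sum_k\rho_{ik}n_k=0$ $(1\le i\le t)$ for the free module of relations among
them. Write $z_a=\sum_k\nu_kn_k$. The matrix $\rho$ and the row $\nu$ define
maps $\ell_a^{\,s}\to\ell_a^{\,t}$ and $\ell_a^{\,s}\to\ell_a$, where the
exponents denote wedge sums.

\begin{theorem}\label{thm:main}
For every odd prime $p$ there is an equivalence
\[
Wh(*)\simeq\Sigma c\vee\bigvee_{a=-1}^{p-3}\Sigma V_a .
\]
Here $V_{-1}=\hofib(e_{-1}U\colon\CP[-1]\to\ell_{-1})$ and $V_0=\CP[0]$. For
$1\le a\le p-3$, and any choices as above,
\[
V_a=\hofib\left(\begin{pmatrix}h_a&\nu\\0&\rho\end{pmatrix}\colon
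\CP[a]\vee\ell_a^{\,s}\longrightarrow\ell_a\vee\ell_a^{\,t}\right).
\]
\end{theorem}

\begin{proof}
By \ref{thm:odd}(a) and \ref{prop:lambda}, the map $\Sigma^{-1}d$ is the wedge
of a unit multiple of $e\colon S\to j$ and the composites of the $h_a$ with the
maps from $\ell_a$ to the cofibers of the $\tau_a$. Its fiber is the wedge of
$c$ and the homotopy pullbacks
\begin{equation}\label{eq:pull}
V_a=\CP[a]\times_{\ell_a}Y_a
\end{equation}
of $h_a$ and $\tau_a$. The cases $a=-1$ and $a=0$ follow from
\ref{thm:odd}(b).

Let $1\le a\le p-3$. By \ref{thm:odd}(c) the class of $\tau_a$ in
$[Y_a,\ell_a]=KU^0(Y_a)=N_a$ is $\theta z_a$ for a unit $\theta$. The
generators $\theta n_1,\dots,\theta n_s$ satisfy the relations $\rho$. They
therefore define a map
\[
L_{K(1)}Y_a\longrightarrow\hofib\bigl(\rho\colon(e_aKU)^s\to(e_aKU)^t\bigr).
\]
Both sides are $K(1)$-local, and the map is an isomorphism on $KU^*$, so it is
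an equivalence. Taking $0$-connected covers gives
$Y_a\simeq\hofib(\rho\colon\ell_a^{\,s}\to\ell_a^{\,t})$. Since
$\theta z_a=\sum\nu_k\theta n_k$, the map $\tau_a$ is the restriction of $\nu$.
The pullback \eqref{eq:pull} is the fiber of
$(h_a,\tau_a)\colon\CP[a]\vee Y_a\to\ell_a$, which is the fiber of the
displayed matrix.
\end{proof}

\sh{A closed formula}
Let $\omega$ be the Teichm\"uller character. For $1\le a\le p-3$, Iwasawa's
construction of the Kubota--Leopoldt functions gives $f_a\in\Lambda_a$ such
that, for $k\equiv a$,
\[
f_a(k)=\begin{cases}
L_p(k+1,\omega^{-a})&\text{for $a$ even,}\\
L_p(-k,\omega^{a+1})&\text{for $a$ odd.}
\end{cases}
\]
For odd $a$ and $k>0$ this value is $-(1-p^k)B_{k+1}/(k+1)$. Comparing the
coefficients $m_k$, using \eqref{eq:moments}, we find
\begin{equation}\label{eq:fh}
f_ah_a=-e_aU\qquad\text{for odd $a\ge1$.}
\end{equation}

The Kummer--Vandiver conjecture at $p$ asserts that $p$ does not divide the
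class number of $\Q(\mu_p)^+$. It holds for $p<2^{31}$ \cite{HHO}.

\begin{theorem}\label{thm:closed}
If the Kummer--Vandiver conjecture holds at $p$, then $Wh(*)$ is equivalent to
\begin{multline}\label{eq:closed}
\Sigma c\vee\Sigma\CP[0]\vee
\Sigma\hofib\bigl(U\colon\CP[\odd]\to\Sigma^{-2}ko\bigr)\\
\vee\bigvee_{\substack{2\le a\le p-3\\ a\text{ even}}}
\Sigma\hofib\bigl((h_a,f_a)\colon\CP[a]\vee\ell_a\to\ell_a\bigr).
\end{multline}
If $p$ is regular, then \eqref{eq:regular} holds.
\end{theorem}

\begin{proof}
Under this hypothesis $N_a\cong\Lambda_a$ for $a$ even and
$N_a\cong\Lambda_a/(f_a)$ for $a$ odd \cite[12.2]{DM}. Also
$e_a(\Cl_\infty(-1))$ is $\Lambda_a/(f_a)$ for $a$ even and zero for $a$ odd
\cite[10.16, 13.22]{Was}. We apply \eqref{eq:cft}. For $a$ even we can take
$s=1$, $t=0$ and $\nu=f_a$. For $a$ odd we can take $s=t=1$, $\nu=1$ and
$\rho=f_a$. Cancelling the entry $\nu=1$ leaves the fiber of $-f_ah_a$, which
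is $e_aU$ by \eqref{eq:fh}.

If $p$ is regular then $\Cl_\infty=0$. So $f_a$ is a unit for $a$ even, and
$V_a\simeq\CP[a]$ for these $a$.
\end{proof}

\section{The prime two}

\begin{theorem}\label{thm:two}
Let $p=2$. The Thom class $U\colon\CPm\to\Sigma^{-2}ku$ has a lift $\tilde U$
to $\hofib(\delta)$, unique up to homotopy, and there is a cofiber sequence
\[
\CPm\xrightarrow{\ \tilde U\ }
\hofib\bigl(\delta\colon\Sigma^{-2}ku\to\Sigma^4ko\bigr)\longrightarrow Wh(*).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:basic} and \ref{thm:rognes}, $Wh(*)$ is the cofiber of
$\Sigma^{-1}d\colon\CPm\to\hofib(\delta)$. Let
$g\in[\CPm,\Sigma^{-2}ku]=x^{-1}R$ be the image of this map. Since $d$ factors
through $\lambda$, we have $g\in D$ by \ref{thm:psi}. Complexifying the
relation $\delta g=0$ gives $(1+\psi^{-1})(\psi^3-1)g=0$, so $m_k(g)=0$ for even
$k>0$. By \ref{lem:Dtwo}, $g=\theta U$ for some $\theta\in\Lambda$. The spectrum
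$Wh(*)$ is connective, so $g$ is onto on $\pi_{-2}$. Thus
$\theta(-1)=m_{-1}(g)$ is a unit, and so is $\theta$.

Next we lift $\theta$ to an automorphism of $\hofib(\delta)$. Let
$\theta'\in\Lambda$ be the unit with $\theta'(k)=\theta(k+2)$. The ring
$\Lambda$ acts on $KO$, compatibly with $r$. Hence $\delta\theta$ and
$\Sigma^4\theta'\circ\delta$ agree as maps to $\Sigma^4KO$. In degrees $\ge-2$,
the only homotopy group of the fiber of $\Sigma^4ko\to\Sigma^4KO$ is $\Z_2$ in
degree $-1$. Since $H^1(ku;\Z_2)=0$, the two maps already agree as maps to
$\Sigma^4ko$. So there is an automorphism $\Theta$ of $\hofib(\delta)$ over
$\theta$. Then $\tilde U=\Theta^{-1}\circ\Sigma^{-1}d$ lifts $U$ and has cofiber
$Wh(*)$.

Two lifts differ by an element of $ko^3(\CPm)$. Because $Sq^2y^{2i-1}=y^{2i}$,
the spectrum $\CPm$ has a filtration with quotients $\Sigma^{4i-2}C\eta$ for
$i\ge0$. The $ko$-cohomology of these lies in even degrees, as
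$C\eta\wedge ko\simeq ku$. Thus $ko^3(\CPm)=0$.
\end{proof}

\begin{corollary}
The statement of \ref{thm:two} holds at every odd regular prime, if $\psi^3$
is replaced in $\delta$ by $\psi^\gamma$ for a topological generator $\gamma$
of $\Z_p^\times$.
\end{corollary}

\begin{proof}
The map $\delta$ is null on $\ell_a$ for $a$ odd, and takes $\ell_a$
isomorphically to a summand for even $a\ne0$. Its fiber is
$j\vee\Sigma^{-2}ko$. The even part of $U$ is the constant $-1/2$. So $U$
lifts, uniquely by parity, to the wedge of $-e/2\colon S\to j$, the null map on
$\HP^\infty$, and $U\colon\CP[\odd]\to\Sigma^{-2}ko$. Now use
\eqref{eq:regular}.
\end{proof}

\section{Homotopy groups}

Here $p$ is odd. By \eqref{eq:hur} and \eqref{eq:moments}, the map $h_a$ is
onto on homotopy for $1\le a\le p-3$. For these $a$ the pullback
\eqref{eq:pull} gives exact sequences
\begin{equation}\label{eq:ses}
0\to\pi_n\hofib(h_a)\to\pi_nV_a\to\pi_nY_a\to0 ,
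\end{equation}
in agreement with \cite[1.2]{BM1}.

\sh{The cokernel of linearization}
Let $v_p$ be the $p$-adic valuation.

\begin{theorem}\label{thm:index}
After completion at an odd prime $p$, the map
$L\colon\pi_nA(*)\to K_n(\Z)$ is onto unless $n=2k+1$ with $k$ a positive
multiple of $p-1$. In that case its cokernel is cyclic of order
$p^{1+v_p(k)}$.

Hence, after inverting $2$, the integral map $\pi_nA(*)\to K_n(\Z)$ is onto
unless $n=4i+1$ with $i\ge1$. In that case its cokernel is cyclic, of order the
odd part of the denominator of $B_{2i}/4i$.
\end{theorem}

\begin{proof}
By \ref{thm:dundas}, a class in $K_n(\Z)$ lifts to $A(*)$ if and only if its
trace lifts to $TC(S)$. The map $e$ is onto on homotopy. So the image of
$\pi_*TC(S)$ is the sum of $\pi_*j$, $\pi_*\Sigma j$ and the images of the
$\Sigma h_a$. We have $Y_{-1}\simeq*$, the map $h_a$ is onto for $a\ge1$, and
$\tau_0$ is an equivalence. The cokernel of $L$ is therefore the cokernel of
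$\Sigma h_0$ on homotopy. By \eqref{eq:hur} and \eqref{eq:moments} this is
$\Z_p/((1+p)^k-1)$ in degree $2k+1$, for $k$ a positive multiple of $p-1$, and
zero in other degrees.

The integral groups are finitely generated, so the second statement follows
from the first and von Staudt's description of the denominators.
\end{proof}

\sh{Necessity of the Kummer--Vandiver condition}
We now prove the converse of \ref{thm:closed}.

\begin{theorem}\label{thm:converse}
If the $p$-completion of $Wh(*)$ is equivalent to the spectrum
\eqref{eq:closed}, then the Kummer--Vandiver conjecture holds at $p$.
\end{theorem}

\begin{proof}
By \eqref{eq:fh}, the spectrum \eqref{eq:closed} is obtained from
\ref{thm:main} by replacing each $Y_a$ in \eqref{eq:pull}, for $a\ge1$, by a
spectrum $Y'_a$. Here $Y'_a=\ell_a$ for $a$ even, and
$Y'_a=\hofib(f_a\colon\ell_a\to\ell_a)$ for $a$ odd. In both cases
$\pi_{4n-1}Y'_a=0$ for all $n$.

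The group $\pi_{4n}Wh(*)$ is finite. Comparing orders by \eqref{eq:ses} and its
analog for $Y'_a$, we find that $\pi_{4n-1}Y_a=0$ for all $a\ge1$ and $n\ge1$.
By \ref{thm:odd}, the groups $K_{4n}(\Z)$ then have no $p$-torsion. This is
equivalent to the Kummer--Vandiver conjecture at $p$ \cite{Ku},
\cite[VI.10]{We}.
\end{proof}

\section{Cohomology}

Let $p$ be odd, let $A$ be the Steenrod algebra, and write $H^*$ for mod $p$
cohomology. In this section $\beta$ is the Bockstein. The module
$H^*(\CP[a])$ has a basis of powers $y^k$, with
$P^iy^k=\binom kiy^{k+i(p-1)}$. The module $H^*(\ell_a)$ is generated by its
bottom class $\iota$, subject to $\beta\iota=\beta P^1\iota=0$. For this, and
for $H^*(\Sigma c)$, see \cite[5.1]{Ro2}. It remains to find $H^*(V_a)$.

We use the usual formula for the Bockstein in a fiber. Suppose that
$f\colon X\to Y$ has fiber $F$, and that a class $v\in H^{2n}(Y;\Z_p)$ satisfies
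$f^*v=pw$. Then the desuspension of $v$ mod $p$ extends from $\Sigma^{-1}Y$ to a
class on $F$ whose Bockstein is the image of $w$, up to a universal sign. The
sign does not affect the isomorphism types below, and we omit it.

Until \ref{thm:coh} we fix $1\le a\le p-3$.

\sh{Fibers of matrices of operations}
Let $Q$ be a matrix with $s$ columns and entries in $\mm\subset\Lambda_a$. Let
$E(Q)$ be the $A$-module with a generator $\iota_k$ of degree $2a$ for each
column, a generator $\epsilon_i$ of degree $2a-1$ for each row, and relations
\[
\beta\iota_k=\beta P^1\iota_k=0,\qquad
\beta\epsilon_i=\sum_k\frac{Q_{ik}(a)}p\,\iota_k,\qquad
\beta P^1\epsilon_i=\sum_k\frac{Q_{ik}(a+p-1)}p\,P^1\iota_k .
\]

\begin{lemma}\label{lem:EQ}
If $Q$ has $t$ rows, the fiber $F$ of $Q\colon\ell_a^{\,s}\to\ell_a^{\,t}$ has
cohomology $E(Q)$. It is an extension
\[
0\to H^*(\ell_a^{\,s})\to E(Q)\to H^*(\Sigma^{-1}\ell_a^{\,t})\to0 .
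\]
\end{lemma}

\begin{proof}
The map $Q$ is zero on the bottom cohomology classes, hence on all of $H^*$.
So $H^*(F)$ is such an extension. In degrees $2a$ and $2a+q$ the
$\Z_p$-cohomology of $\ell_a$ is free of rank one, on lifts of $\iota$ and
$P^1\iota$. An operation $\theta$ acts there by $\theta(a)$ and $\theta(a+p-1)$,
as one sees rationally. The Bockstein formula now gives the stated relations in
$H^*(F)$, and so a surjection $E(Q)\to H^*(F)$.

In $E(Q)$ the $\iota_k$ generate a quotient of $H^*(\ell_a^{\,s})$, and dividing
by them leaves $H^*(\Sigma^{-1}\ell_a^{\,t})$. Counting dimensions shows that the
surjection is bijective.
\end{proof}

\sh{The fiber of $h_a$}
The next lemma lets us replace $h_a$ by a more convenient class. It goes back
to McGibbon's study of the stable self-maps of $\CP^\infty$ \cite{Mc}.

\begin{lemma}\label{lem:aut}
Any two maps $\CP[a]\to\ell_a$ that are isomorphisms on $\pi_{2a}$ differ by an
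automorphism of $\CP[a]$.
\end{lemma}

\begin{proof}
The homomorphism $[\CP[a],\CP[a]]\to e_axR$ given by $f\mapsto f^*(e_ax)$ is
continuous, with compact source. The degree $n$ self-maps of $\CP^\infty$ show
that its image contains the elements $e_a((1+x)^n-1)$. These span a dense
subgroup, so the homomorphism is onto.

If $g=f^*(e_ax)$, then $f$ has degree $m_k(g)$ on $H_{2k}$. For positive
$k\equiv a$ we have $m_k(g)\equiv m_a(g)\bmod p$, since $n^k\equiv n^a$. So $f$
is an equivalence whenever $m_a(g)$ is a unit. Both given maps thus differ from
$e_ax$ by automorphisms.
\end{proof}

Let $\epsilon$ generate $H^*(\Sigma^{-1}\ell_a)$, and let
$J=\{\theta\epsilon\mid\theta\in A,\ \theta y^a=0\}$. For a finite sequence
$\rr=(r_1,r_2,\dots)$ of non-negative integers put $|\rr|=\sum r_i$ and
\[
c_\rr=(-1)^{|\rr|}\,a\,\frac{(k+|\rr|-1)!}{k!\,r_1!\,r_2!\cdots},
\qquad\text{where } k=a+\sum_ir_i(p^i-1).
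\]
Let $P^\rr$ be the Milnor basis element and $\chi$ the conjugation. Given a
homogeneous $\theta\epsilon\in J$, write the image of $\theta$ in the quotient
of $A$ by the two-sided ideal $(\beta)$ as $\sum u_\rr\chi(P^\rr)$, with
coefficients lifted to $\Z_p$. Put
\[
b(\theta\epsilon)=\frac1p\Bigl(\sum_\rr u_\rr c_\rr\Bigr)y^k
\in H^*(\CP[a])/Ay^a .
\]
The proof below shows that this is well defined.

\begin{proposition}\label{prop:G}
The cohomology of $\hofib(h_a)$ is the vector space
$G_a=(H^*(\CP[a])/Ay^a)\oplus J$, with
\[
P^i(w,v)=(P^iw,P^iv),\qquad\beta(w,v)=(b(v),\beta v).
\]
The map to $H^*(\Sigma^{-1}\ell_a)$ is the projection to $J$.
\end{proposition}

\begin{proof}
Let $x_{BP}$ be the orientation of $BP$, and let
$g\colon\CP[a]\to\Sigma^{2a}BP$ be the restriction of $x_{BP}^a$. By
\ref{lem:aut} we may replace $h_a$ by the composite of $g$ with the standard map
$\Sigma^{2a}BP\to\ell_a$. Let $F$ be the fiber of this composite and $F'$ the
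fiber of $g$. Recall that $H^*(BP)=A/(\beta)$.

The cohomology of $F'$ is an extension with submodule $H^*(\CP[a])/Ay^a$, in
even degrees. The quotient is the image $\bar J$ of $J$ in
$H^*(\Sigma^{2a-1}BP)$, in odd degrees. By parity, the extension splits over
the operations $P^i$. The Bockstein is zero on the even part. On the odd part
it is determined by $g^*$ in $\Z_p$-cohomology, which we now compute.

We have $H_*(BP;\Z_p)=\Z_p[l_1,l_2,\dots]$, where
$\log(T)=T+\sum l_iT^{p^i}$, and $l_i$ reduces to $\chi(\xi_i)$ mod $p$
\cite[Chapter~4]{Ra}. The basis dual to the monomials $l^\rr$ thus lifts the
basis $\chi(P^\rr)$. The Hurewicz image of $x_{BP}$ is the inverse series
$\exp(y)$. So $g^*$ sends the dual of $l^\rr$ to $y^k$ times the coefficient of
$l^\rr y^k$ in $\exp(y)^a$. By Lagrange inversion this is the coefficient of
$l^\rr T^{k-a}$ in
\[
\frac ak\Bigl(1+\sum_il_iT^{p^i-1}\Bigr)^{-k},
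\]
which is $c_\rr$. It follows that $\chi(P^\rr)y^a=c_\rr y^k$. Hence
$\sum u_\rr c_\rr$ is divisible by $p$, and a change of lifts alters $b$ by an
element of $Ay^a$. The Bockstein formula shows that $\beta$ is given by $b$ on
the odd part of $H^*(F')$.

Finally, $F'\to F$ induces a map of extensions that is the identity on
$H^*(\CP[a])/Ay^a$ and the projection $J\to\bar J$ on quotients. So $H^*(F)$ is
the pullback $H^*(F')\times_{\bar J}J$, which is $G_a$.
\end{proof}

\sh{The Whitehead spectrum}
We can now assemble the answer.

\begin{theorem}\label{thm:coh}
For every odd prime $p$, the $A$-module $H^*(Wh(*))$ is the direct sum of
$H^*(\Sigma c)$ and the suspensions of the following modules.

{\rm(a)} $H^*(V_0)=H^*(\CP[0])$, and $H^*(V_{-1})$ is the desuspension of the
kernel of the surjection $H^*(\ell_{-1})\to H^*(\CP[-1])$.

{\rm(b)} Let $1\le a\le p-3$ and $z_a\notin\mm N_a$. Choose a minimal
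presentation of $N_a$ with $n_1=z_a$. Then
\[
H^*(V_a)\cong\bigl(H^*(\CP[a])\oplus E(\rho)\bigr)\big/A(y^a-\iota_1).
\]

{\rm(c)} Let $1\le a\le p-3$ and $z_a\in\mm N_a$. Choose a minimal presentation
of $N_a$, and let $Q$ be $\rho$ with $\nu$ adjoined as row number $0$. Then
\[
H^*(V_a)\cong G_a\times_{H^*(\Sigma^{-1}\ell_a)}E(Q),
\]
where $\epsilon_0$ maps to $\epsilon$ and the other generators of $E(Q)$ map to
zero.
\end{theorem}

\begin{proof}
Part (a) is immediate from \ref{thm:main}; the map is onto because
$P^iy^{-1}\ne0$ for all $i$. In a minimal presentation the entries of $\rho$
lie in $\mm$, so $H^*(Y_a)=E(\rho)$ by \ref{lem:EQ}.

In case (b), the homomorphism $\tau_a^*$ takes $\iota$ to $\iota_1$ and is
injective. The Mayer--Vietoris sequence of \eqref{eq:pull} is then short exact,
and gives the stated quotient.

In case (c), the entries of $\nu$ also lie in $\mm$, so
$\hofib(\tau_a)=\hofib(Q)$ has cohomology $E(Q)$. The fiber $V_a$ of
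$(h_a,\tau_a)$ is the homotopy pushout of
\[
\hofib(h_a)\longleftarrow\Sigma^{-1}\ell_a\longrightarrow\hofib(\tau_a).
\]
The right hand map is onto in cohomology. The Mayer--Vietoris sequence and
\ref{prop:G} give the stated pullback.
\end{proof}

\begin{example}
Let $p$ be regular. For even $a$ we have $H^*(V_a)=H^*(\CP[a])$. For odd
$a\ge1$ we have $N_a=0$ and $H^*(V_a)=G_a$. This determines the extension in
\cite[5.4]{Ro2}. For $a=1$ and $\rr=(2)$ we get $c_\rr=p$, and so
$b(P^2\epsilon)=y^{2p-1}$. That is the Bockstein detected in
\cite[5.6(b)]{Ro2}.
\end{example}

\section{An application to concordance spaces}

Let $C(D^n)$ be the space of smooth concordances of the $n$-disc. By the stable
parametrized $h$-cobordism theorem \cite{WJR} and Igusa's stability theorem
\cite{Ig}, there is a map $C(D^n)\to\Omega^2\Omega^\infty Wh(*)$ that is
$k$-connected when $n\ge\max\{2k+7,3k+4\}$. Thus \ref{thm:main} and
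\ref{thm:two} describe the $p$-complete Postnikov sections of $C(D^n)$ in this
range, at every prime. They also show how far the rationally nontrivial
concordances are from generating the $K$-groups of the integers.

\begin{corollary}
Let $i\ge1$ and $n\ge12i+4$. After inverting $2$, the cokernel of
\[
\pi_{4i-1}C(D^n)\cong\pi_{4i+1}Wh(*)\xrightarrow{\ L\ }K_{4i+1}(\Z)
\]
is isomorphic to the image of $J$ in $\pi_{4i-1}(S)$.
\end{corollary}

\begin{proof}
The unit $\pi_{4i+1}(S)\to K_{4i+1}(\Z)$ is zero at odd primes, since
$\pi_{4i+1}j=0$. So this is the cokernel in \ref{thm:index}. The image of $J$
in $\pi_{4i-1}(S)$ is cyclic, of order the denominator of $B_{2i}/4i$.
\end{proof}

\end{document}
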